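# Every dynamical pair is quasi-adelic: Tate's variation theorem for polarized dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mavraki and Ye introduced quasi-adelic measures, proved an equidistribution theorem and a height formula for them, and predicted that every dynamical pair is quasi-adelic. We prove this. More generally, for every polarized endomorphism and every section over a curve, the fiberwise canonical height is a Weil height on the curve. This answers a question of Call and Silverman for polarized systems, in every dimension and over every product formula field. The main tool is a Harnack inequality for degenerating escape rates, with a constant independent of the place.

## 1. Introduction

### 1.1. The problem

Let $X$ be a smooth projective geometrically connected curve over a number field $K$, and put $k=K(X)$. Let $V$ be a projective variety over $k$. An endomorphism $f$ of $V$ is *polarized* by an ample line bundle $L$ if $f^*L\cong L^{\otimes d}$ with $d\ge2$. A point $a\in V(k)$ then has a geometric canonical height $\hat h_f(a)$. For all but finitely many $x\in X(\overline K)$, its specialization has a canonical height $\hat h_{f_x}(a_x)$.

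Call and Silverman [CS, Theorem 4.1] proved that
$$\hat h_{f_x}(a_x)=\hat h_f(a)\,h_X(x)+o(h_X(x))$$
for any height $h_X$ of degree one. They asked whether Tate's theorem for elliptic surfaces [Ta] extends to dynamics. In the form of [MY, Question 1.5], the question is whether there is a real divisor $D$ on $X$ with
$$\hat h_{f_x}(a_x)=h_D(x)+O(1),\qquad \deg D=\hat h_f(a). \tag{1.1}$$

Mavraki and Ye [MY] studied the case $X=\mathbb P^1$, $V=\mathbb P^1$. They call a family of probability measures $(\mu_v)$, one on each Berkovich projective line, *quasi-adelic* if it has continuous potentials whose oscillations are summable over the places. The potentials are taken relative to the standard measures.

They proved that small points equidistribute for every quasi-adelic measure (their Theorem 1.1). They proved (1.1) under the hypothesis that the canonical measure $\mu_{f,a}$ is quasi-adelic (Theorem 1.4). They verified this hypothesis for the maps $\lambda z/(z^2+tz+1)$, with $\lambda\ne1$ a root of unity and a general starting point (Theorem 1.3), and predicted that it always holds.

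### 1.2. The best previous results

The equidistribution theorem has since been widely extended [BS, CM, Ga, YZ]. In particular, small parameters are now known to equidistribute without the quasi-adelic hypothesis [Ga, YZ]. Those methods tolerate an unbounded error at the degenerate parameters, so they give neither quasi-adelicity nor (1.1). To my knowledge, the best results on these two questions are the following.

* **General polarized systems.** Ingram [I3] improved the Call–Silverman error term to $O(h_X^{2/3})$, and to $O(h_X^{1/2})$ when $X=\mathbb P^1$.
* **Maps of $\mathbb P^1$.** DeMarco and Mavraki [DM] proved (1.1), with continuous and summable local errors, when $a$ is *totally Fatou*. This means that $a$ lies in the non-archimedean Fatou set at every place of $k$.
* **Special classes.** Formula (1.1) is known for abelian varieties [Ta, Gr], for polynomials [I1], for certain polynomial maps in several variables [I2], and for the rational maps treated in [GHT, GM].
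* **The local problem.** Favre and Gauthier [FG] proved that the local error is continuous at a degenerate parameter for polynomials. DeMarco and Okuyama [DO] showed that it can tend to $-\infty$ for rational maps over $\mathbb C$. They expected continuity for all algebraic pairs defined over $\overline{\mathbb Q}$. Favre records the same expectation for Lyapunov exponents [Fa, after Problem 1].

### 1.3. New results

From now on $K$ is any *product formula field*, of any characteristic. Thus $K$ carries pairwise inequivalent nontrivial absolute values $|\cdot|_v$ and weights $n_v>0$. For each $c\in K^*$ we have $|c|_v=1$ for almost all $v$, and $\sum_vn_v\log|c|_v=0$. "Almost all" means all but finitely many.

**Theorem A.** *Let $(V,f,L)$ be a polarized dynamical system over $k=K(X)$, and let $a\in V(k)$. There is a real divisor $D$ on $X$, of degree $\hat h_f(a)$, such that*
$$\hat h_{f_x}(a_x)=h_D(x)+O(1)$$
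*for $x\in X(\overline K)$ outside a finite set. If $X=\mathbb P^1$, then*
$$\hat h_{f_x}(a_x)=\hat h_f(a)\,h(x)+O(1).$$
*If $K$ is a number field and $h_X\ge1$ is any height of degree one on $X$, then $\hat h_{f_x}(a_x)=\hat h_f(a)h_X(x)+O(h_X(x)^{1/2})$.*

Theorem A follows from a statement about the individual places. Let $\mathbb C_v$ be the completion of an algebraic closure of $K_v$. Let $X_v^{\rm an}$ be the Berkovich analytification of $X$ over $\mathbb C_v$; at an archimedean place it is $X(\mathbb C)$, with the usual absolute value. All norms of vectors are maximum norms.

For a nonzero vector $B=(B_i)$ with entries in $k$, put
$$\operatorname{ord}_\gamma B=\min_i\operatorname{ord}_\gamma B_i,\qquad [B]=-\sum_{\gamma\in X(\overline K)}(\operatorname{ord}_\gamma B)\,\gamma .$$
A *Weil function* for a real divisor $D$ is a family $\lambda_{D,v}=\sum_jc_j\log\|B^{(j)}\|_v$, where the sum is finite, $c_j\in\mathbb R$, and $\sum_jc_j[B^{(j)}]=D$.

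Let $f$ be an endomorphism of $\mathbb P^N_k$ given by a tuple $F$ of forms of degree $d\ge2$ with nonzero resultant. Let $A\in k^{N+1}\setminus\{0\}$ lift $a\in\mathbb P^N(k)$. Set
$$A_n=F^n(A),\qquad G_v=\lim_{n\to\infty}d^{-n}\log\|A_n\|_v,\qquad D=\lim_{n\to\infty}d^{-n}[A_n].$$
The existence of these limits is recalled in §3.3.

**Theorem B.** *Let $\lambda_D$ be any Weil function for $D$. For every place $v$, the function $E_v=G_v-\lambda_{D,v}$ extends to a continuous real-valued function on $X_v^{\rm an}$, and*
$$\sum_vn_v\sup_{X_v^{\rm an}}|E_v|<\infty .$$

**Corollary C.** *Let $f\in K(t)(z)$ have degree at least $2$, and let $a\in K(t)$ satisfy $\hat h_f(a)>0$, so that $\mu_{f,a}$ is defined. Then $\mu_{f,a}$ is quasi-adelic.*

So the quasi-adelicity in [MY, Theorem 1.3] holds for every pair. Their Theorem 1.1 applies to every canonical measure, and their Theorem 1.4 becomes unconditional. One cannot replace "quasi-adelic" by "adelic", by [MY, Theorem 1.3].

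Part of the argument needs no arithmetic.

**Theorem D.**

1. *Let $\mathbb K$ be $\mathbb C$ or a complete, algebraically closed, nontrivially valued non-archimedean field. Let $F$ and $A$ be as above, with $k$ replaced by the field of meromorphic germs at $0\in\mathbb K$. There is $\delta\in\mathbb R$ such that*
$$g(t)=\lim_{n\to\infty}d^{-n}\log\|A_n(t)\|-\delta\log(1/|t|)$$
*is $o(\log(1/|t|))$ and has a limit in $[-\infty,\infty)$ as $t\to0$.*

2. *Let $f_t$ be a meromorphic family of complex rational maps of degree $d\ge2$. Write its Lyapunov exponent as*
$$\operatorname{Lyap}(f_t)=\alpha\log(1/|t|)+\mathcal E(t),\qquad \mathcal E(t)=o(\log(1/|t|)).$$
*Then $\mathcal E$ has a limit in $[-\infty,\infty)$ at $0$. The limit is finite if the family is algebraic and defined over $\overline{\mathbb Q}$, with $t$ a local coordinate on the base curve.*

The $o(\log)$ estimates are known [D2, Fa]; the existence of the limits is new. Thus divergence to $-\infty$, as in [DO], is the only possible failure of continuity. Theorems B and D confirm the expectations of DeMarco–Okuyama and Favre.

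We do not prove that $D$ has rational coefficients. We also do not decide the conjecture of [DM] that every non-preperiodic point is totally Fatou. Our proof makes no distinction between Fatou and Julia points.

### 1.4. Method and credit

Near a degenerate parameter $t=0$, let $g_v$ be $G_v$ with its logarithmic pole removed. Put $g_v(0)=\limsup_{t\to0}g_v(t)$. The product formula shows that the numbers $g_v(0)$ are finite and summable. A Harnack inequality then shows that the single number $g_v(0)$ controls $g_v$ on a whole disc, with a constant independent of $v$.

The normalization of $g_v$ is DeMarco's [D2], and its upper bound by the maximum principle appears in [DO, Lemma 2.1]. The product formula was applied at a degenerate parameter in [DWY, MY], and in a related way to birational maps in [JR]. Choosing the iterate according to the scale occurs in [DWY, MY, I3]. The new ingredient is Proposition 2.1(b).

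## 2. A Harnack inequality

Let $\mathbb K$ be as in Theorem D. Put $\kappa=2$ if $\mathbb K=\mathbb C$ and $\kappa=1$ otherwise. Fix $0<\rho\le1$, and write
$$\Delta=\{t\in\mathbb K:|t|<\rho\},\qquad \overline\Delta(t,\varepsilon)=\{s\in\mathbb K:|s-t|\le\varepsilon\},\qquad \ell(t)=\log(1/|t|).$$
Radii of closed discs are always taken in $|\mathbb K^*|$, a dense divisible subgroup of $\mathbb R_{>0}$.

An *analytic vector* $\Phi$ on $\Delta$ is a finite tuple of power series converging on $\Delta$. For $\overline\Delta(t,\varepsilon)\subset\Delta$, let $\|\Phi\|_{t,\varepsilon}$ be the supremum of $\|\Phi\|$ on that disc. We use three classical facts.

* **Maximum principle.** The value $\|\Phi\|_{t,\varepsilon}$ is attained on the circle $|s-t|=\varepsilon$.
* **Three circles theorem.** $\log\|\Phi\|_{t,\varepsilon}$ is a convex function of $\log\varepsilon$.
* **Schwarz lemma.** For $0<\theta\le1$,
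$$\|\Phi\|_{t,\theta\varepsilon}\le\kappa\max\{\|\Phi(t)\|,\ \theta\|\Phi\|_{t,\varepsilon}\}.$$

Over $\mathbb C$ they are applied coordinatewise. The last comes from the Schwarz–Pick bound $|\phi(s)|\le|\phi(t)|+\theta\|\phi\|_{t,\varepsilon}$ for $|s-t|\le\theta\varepsilon$. In the non-archimedean case they follow from the formula $\|\Phi\|_{t,\varepsilon}=\max_j\|c_j\|\varepsilon^j$, where $\Phi(s)=\sum_jc_j(s-t)^j$. This maximum is attained on all but finitely many residue classes of the disc.

**Proposition 2.1.** *Let $d\ge2$ and $Q\ge1$ be integers, and put $C=(48d+18)Q+4$. Let $g:\Delta\setminus\{0\}\to\mathbb R$ be a function, and let $\Phi_n$, for $n\ge0$, be analytic vectors on $\Delta$ such that*
$$|g|\le Q\ell,\qquad \bigl|d^ng-\log\|\Phi_n\|\bigr|\le Q\ell\qquad\text{on }\Delta\setminus\{0\}. \tag{2.1}$$
*Define*
$$g_n=d^{-n}\log\|\Phi_n\|,\qquad M(t,\varepsilon)=\sup_{\overline\Delta(t,\varepsilon)\setminus\{0\}}g,\qquad g(0)=\limsup_{t\to0}g(t).$$

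**(a)** *We have $\limsup_n g_n(0)\le g(0)<+\infty$.*

**(b)** *If $g(0)>-\infty$, $t\ne0$, and $R:=\kappa|t|^{1/3}<\rho$, then*
$$g(t)\ge g(0)-C\bigl(M(0,R)-g(0)\bigr).$$

**(c)** *We have $g(t)\to g(0)$ in $[-\infty,\infty)$ as $t\to0$.*

**(d)** *If $\mathbb K$ is non-archimedean and $\rho=1$, then $g_n(0)\le0$ for all $n$, and*
$$(C+1)\,g(0)\le g(t)\le0\qquad\text{for all }t\in\Delta.$$

*Proof.* **Step 1: suprema on discs.** Suppose $\overline\Delta(t,\varepsilon)\subset\Delta$ and $\varepsilon\ne|t|$. Then $\ell$ is bounded on the circle $|s-t|=\varepsilon$, so $g_n\to g$ uniformly there. By the maximum principle, $d^{-n}\log\|\Phi_n\|_{t,\varepsilon}$ converges to the supremum of $g$ on that circle. Since $g_n\to g$ pointwise on $\Delta\setminus\{0\}$, this limit is at least $M(t,\varepsilon)$. Hence
$$M(t,\varepsilon)=\sup_{|s-t|=\varepsilon}g(s)=\lim_{n\to\infty}d^{-n}\log\|\Phi_n\|_{t,\varepsilon}. \tag{2.2}$$
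Take $t=0$. For every radius $R<\rho$, (2.1), (2.2) and the maximum principle give
$$\limsup_ng_n(0)\le M(0,R)\le Q\log(1/R),\qquad g_n(0)\le2Q\log(1/R). \tag{2.3}$$
As $R\to0$, $M(0,R)$ decreases to $g(0)$. This proves (a).

**Step 2: halving the oscillation.** Fix $t$ and $R$ as in (b), and put $r=|t|$ and $\tau=\log(1/r)$. If $\mathbb K=\mathbb C$, then $r<1/8$. So $\log\kappa\le\tau$ in all cases. Since $\overline\Delta(t,r^{1/3})\subset\overline\Delta(0,R)$, we may define
$$\varphi(x)=M(t,r^x)\qquad(x\in\mathbb Q,\ x\ge1/3).$$
This function is finite, nonincreasing, and at least $g(t)$. Put
$$\omega=\varphi(2)-g(t),\qquad b=(8d+3)Q.$$
We claim that
$$\varphi(2+b)-g(t)\le\omega/2. \tag{2.4}$$
This is clear if $\omega=0$, so assume $\omega>0$.

Set $\Phi_n=1$ for $n<0$. By the first inequality in (2.1), the second then holds for every $n\in\mathbb Z$. Every $s\in\overline\Delta(t,r^2)$ satisfies $|s|\ge r^2$, so $\ell(s)\le2\tau$. Therefore, for all such $s$ and all $n\in\mathbb Z$,
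$$\left|d^n\bigl(g(s)-g(t)\bigr)-\log\frac{\|\Phi_n(s)\|}{\|\Phi_n(t)\|}\right|\le3Q\tau. \tag{2.5}$$
Choose $n\in\mathbb Z$ with
$$8Q\tau\le d^n\omega<8dQ\tau.$$
By (2.5), $\|\Phi_n\|_{t,r^2}\le r^{-b}\|\Phi_n(t)\|$. The Schwarz lemma with $\theta=r^b$ gives
$$\|\Phi_n\|_{t,r^{2+b}}\le\kappa\|\Phi_n(t)\|.$$
Applying (2.5) again, we obtain
$$d^n\bigl(\varphi(2+b)-g(t)\bigr)\le\log\kappa+3Q\tau\le4Q\tau\le d^n\omega/2 .$$
This proves (2.4). Equivalently,
$$\omega\le2\bigl(\varphi(2)-\varphi(2+b)\bigr). \tag{2.6}$$

**Step 3: convexity.** By (2.2) and the three circles theorem, $\varphi$ is convex on the set of rationals $x\ge1/3$ with $x\ne1$. Put $\sigma=3\bigl(\varphi(1/3)-\varphi(2/3)\bigr)$. Comparing slopes gives
$$\varphi(2/3)-\varphi(2)\le\tfrac43\sigma,\qquad \varphi(2)-\varphi(2+b)\le b\sigma .$$
The disc $\overline\Delta(t,r^{2/3})$ is a neighborhood of $0$, so $\varphi(2/3)\ge g(0)$. Also $\varphi(1/3)\le M(0,R)$. Hence $\sigma\le3(M(0,R)-g(0))$. With (2.6), this gives
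$$g(0)-g(t)\le\varphi(2/3)-\varphi(2)+\omega\le\bigl(\tfrac43+2b\bigr)\sigma\le(4+6b)\bigl(M(0,R)-g(0)\bigr).$$
Since $4+6b=C$, this is (b).

**Step 4: the remaining assertions.** If $g(0)=-\infty$, then (c) holds by the definition of $g(0)$. Otherwise (b) gives $\liminf_{t\to0}g(t)\ge g(0)$, which proves (c).

For (d), let $R\to1$ in (2.3). This gives $g\le0$ and $g_n(0)\le0$. The lower bound is trivial if $g(0)=-\infty$. Otherwise (b) applies to every $t\in\Delta\setminus\{0\}$, and $M(0,R)\le0$ gives $g(t)\ge(C+1)g(0)$. ∎

## 3. Algebraic preliminaries

### 3.1. Heights and Weil functions

Only finitely many places are archimedean, since $|2|_v>1$ at each of them. Fix embeddings $\overline K\subset\mathbb C_v$. For a family of functions $\phi=(\phi_v)$ and a point $x\in X(\overline K)$ with set of conjugates $O(x)$, put
$$h_\phi(x)=\frac1{\#O(x)}\sum_{x'\in O(x)}\sum_vn_v\phi_v(x').$$
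Up to a bounded function, the Weil height $h_D$ is $h_{\lambda_D}$.

Let $K'/K$ be a finite extension. Give each place $w\mid v$ the weight $n_v$ times the proportion of $K$-embeddings $K'\to\mathbb C_v$ that induce $w$. Then $K'$ is a product formula field, $\sum_{w\mid v}n_w=n_v$, and $\mathbb C_w\cong\mathbb C_v$ over $K$. So it suffices to prove Theorem B after a finite extension of $K$.

The following lemma is due to Weil; compare [BG, Chapter 2].

**Lemma 3.1.** *A Weil function for $D$ extends continuously to $X_v^{\rm an}\setminus\operatorname{supp}D$ for every $v$. If $D=0$, it vanishes identically for almost all $v$.*

*Proof.* For continuity at a point, factor a power of a local uniformizer out of each $B^{(j)}$. The resulting logarithmic terms cancel if the point is not in $\operatorname{supp}D$.

Now let $D=0$. The real linear relations among the $[B^{(j)}]$ are spanned by integer relations, and $\|B\otimes B'\|=\|B\|\,\|B'\|$. So it suffices to treat $\log\|B\|-\log\|B'\|$ with $[B]=[B']$.

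If $B'_j\ne0$, then $B_i/B'_j$ lies in every valuation ring of $k$ containing the $K$-algebra generated by the ratios $B'_l/B'_j$. It is therefore integral over that algebra. For almost all $v$, the finitely many resulting monic equations have $v$-integral coefficients. At a given point, choose $j$ with $|B'_j|_v$ maximal. The equations then give $\|B\|_v\le\|B'\|_v$. The reverse inequality follows by symmetry. ∎

Since $X_v^{\rm an}$ is compact, it suffices to prove Theorem B for one choice of $\lambda_D$.

### 3.2. Coordinate discs at all places

Let $\Sigma\subset X(K)$ be finite, let $\gamma\in\Sigma$, and let $u\in k$ be a uniformizer at $\gamma$. Choose an affine open neighborhood $W$ of $\gamma$ with $W\cap\Sigma=\{\gamma\}$, on which $u$ is regular and vanishes only at $\gamma$.

Choose generators $y=(y_1,\dots,y_m)$ of the $K$-algebra $\mathcal O(W)$ with $y_1=u$ and $y(\gamma)=0$. Then $y$ is a closed embedding of $W$ in $\mathbb A^m$, and it has a pole at every point of $X\setminus W$. Hence
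$$\lambda_{\gamma,v}=\log\|(1,y)\|_v-\log\|y\|_v=\log^+\frac1{\|y\|_v} \tag{3.1}$$
is a Weil function for the divisor $\gamma$.

**Lemma 3.2.** *There are radii $\rho_v\in(0,1]$, equal to $1$ for almost all $v$, and maps $\psi_v:\{t\in\mathbb C_v:|t|_v<\rho_v\}\to W(\mathbb C_v)$ with the following properties.*

1. *For each $\phi\in\mathcal O(W)$, the expansion of $\phi$ in $K[[u]]$ converges for $|t|_v<\rho_v$, and its sum is $\phi(\psi_v(t))$. In particular $u(\psi_v(t))=t$.*
2. *We have $|t|_v\le\|y(\psi_v(t))\|_v\le|t|_v/\rho_v$.*
3. *If $x\in W(\mathbb C_v)$ and $\|y(x)\|_v<\rho_v$, then $x=\psi_v(u(x))$.*

*These properties persist if finitely many of the $\rho_v$ are decreased.*

*Proof.* Each $y_i/u$ is regular on $W$. So $y=uP(y)$ for a polynomial map $P:\mathbb A^m\to\mathbb A^m$ over $K$. Choose $\rho_v\le1$ such that $P$ is bounded by $1/\rho_v$ and is $(1/\rho_v)$-Lipschitz on the closed unit polydisc of $\mathbb C_v^m$. We take $\rho_v=1$ when $v$ is non-archimedean and $P$ has $v$-integral coefficients.

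For $|t|_v\le R<\rho_v$, the map $z\mapsto tP(z)$ sends the polydisc into itself and contracts distances by a factor at most $R/\rho_v$. Therefore the polynomial vectors
$$Y^{(0)}=0,\qquad Y^{(j+1)}(t)=tP(Y^{(j)}(t))$$
converge uniformly on $|t|_v\le R$ to an analytic vector $Y(t)$. This is the unique solution of $z=tP(z)$ in the polydisc.

By induction, $Y^{(j)}(u)\equiv y\pmod{u^{j+1}}$. So the Taylor series of $Y$ is the expansion of $y$ in $K[[u]]$. In particular, $Y(t)$ satisfies the equations of $W$ and defines a point $\psi_v(t)$ for which (1) holds. Property (2) follows from $y_1=u$ and $Y=tP(Y)$. Property (3) follows from uniqueness of the fixed point. ∎

### 3.3. The telescoping estimate

Let $F$ and $A$ be as in Theorem B. Choose a nonempty affine open $U\subset X$ on which $A$ and the coefficients of $F$ are regular, and on which $A$ and $\operatorname{Res}F$ vanish nowhere. Put $\Sigma=(X\setminus U)(\overline K)$. Each $A_n$ is regular and nowhere zero on $U$, so $[A_n]$ is supported on $\Sigma$.

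The Nullstellensatz gives identities
$$1=A^*\cdot A,\qquad z_i^{\nu}=\sum_jH_{ij}(z)F_j(z)\quad(0\le i\le N).$$
Here $A^*\in\mathcal O(U)^{N+1}$, and the $H_{ij}\in\mathcal O(U)[z]$ are homogeneous of degree $\nu-d$.

Let $B$ be the vector listing $1$, the entries of $A$ and $A^*$, and the coefficients of the $F_j$ and $H_{ij}$. Put $\beta_v=\log\|B\|_v+c_v$, where $c_v=0$ at non-archimedean places and $c_v$ is a sufficiently large constant at archimedean places. The triangle inequality gives, on $U_v^{\rm an}$,
$$\bigl|\log\|A\|_v\bigr|\le\beta_v,\qquad \bigl|\log\|A_{n+1}\|_v-d\log\|A_n\|_v\bigr|\le\beta_v .$$
Summing a geometric series shows that $G_v$ exists, is continuous on $U_v^{\rm an}$, and satisfies
$$|G_v|\le2\beta_v,\qquad \bigl|d^nG_v-\log\|A_n\|_v\bigr|\le\beta_v\quad(n\ge0). \tag{3.2}$$

The same argument applies to the absolute value $e^{-\operatorname{ord}_\gamma}$ on $k$. Put $q_\gamma=-\operatorname{ord}_\gamma B\ge0$. We find that $D=\sum_{\gamma\in\Sigma}\delta_\gamma\gamma$ exists, and that
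$$|\delta_\gamma|\le2q_\gamma,\qquad |d^n\delta_\gamma+\operatorname{ord}_\gamma A_n|\le q_\gamma\quad(n\ge0). \tag{3.3}$$
The divisor $D$ lies in the finite-dimensional real span of the $[A_n]$, so it has a Weil function.

## 4. Proof of Theorem B

After a finite extension we may assume $\Sigma\subset X(K)$. We use the Weil function $\lambda_{D,v}=\sum_{\gamma\in\Sigma}\delta_\gamma\lambda_{\gamma,v}$ given by (3.1).

In Steps 1–3 we fix $\gamma\in\Sigma$, take $u,W,y,\rho_v,\psi_v$ from §3.2, and abbreviate
$$q=q_\gamma,\qquad \delta=\delta_\gamma,\qquad e_n=\operatorname{ord}_\gamma A_n.$$

### Step 1. Proposition 2.1 applies with one constant at all places

The entries of $u^qB$ lie in $\mathcal O(W)$, so they are polynomials in $y$. By Lemma 3.2(2), $\|y\circ\psi_v\|_v\le1$. Hence
$$\beta_v(\psi_v(t))\le q\,\ell(t)+c'_v,$$
with constants $c'_v\ge0$ that vanish for almost all $v$. Decrease finitely many $\rho_v$ so that $c'_v\le\log(1/\rho_v)$. Then, at every place,
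$$\beta_v(\psi_v(t))\le(q+1)\ell(t)\qquad(0<|t|_v<\rho_v). \tag{4.1}$$

The vector $u^{-e_n}A_n$ has entries in $\mathcal O(W)$. Let $\Phi_n\in K[[t]]^{N+1}$ be its expansion in $t=u$. It does not depend on $v$, it converges for $|t|_v<\rho_v$, and
$$\Phi_n(0)\in K^{N+1}\setminus\{0\}. \tag{4.2}$$
Define
$$g_v(t)=G_v(\psi_v(t))-\delta\,\ell(t).$$
Then
$$d^ng_v-\log\|\Phi_n\|_v=\bigl(d^nG_v-\log\|A_n\|_v\bigr)\circ\psi_v-(d^n\delta+e_n)\,\ell .$$
By (3.2), (3.3) and (4.1), both inequalities in (2.1) hold with $Q=4q+2$. So Proposition 2.1 applies at every place, with a constant $C_\gamma$ independent of $v$. In particular, $g_v(t)$ tends to a limit $g_v(0)\in[-\infty,\infty)$.

### Step 2. The values $g_v(0)$ are finite and summable

Let $S$ be the finite set consisting of the archimedean places and the places with $\rho_v<1$. By (4.2), the product formula applies to some coordinate of $\Phi_n(0)$, and gives
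$$\sum_vn_v\log\|\Phi_n(0)\|_v\ge0 .$$
By Proposition 2.1(d), the terms with $v\notin S$ are at most $0$. So for every finite set $T\supset S$,
$$\sum_{v\in T}n_v\,d^{-n}\log\|\Phi_n(0)\|_v\ge0 .$$
Let $n\to\infty$ and apply Proposition 2.1(a). We obtain
$$\sum_{v\in T}n_v\,g_v(0)\ge0 .$$
No term equals $+\infty$, and $T$ may contain any given place. Hence every $g_v(0)$ is finite. Since $g_v(0)\le0$ for $v\notin S$, we also obtain
$$\sum_{v\notin S}n_v|g_v(0)|\le\sum_{v\in S}n_v\,g_v(0)<\infty . \tag{4.3}$$

### Step 3. Continuity

The function $E_v$ is continuous on $U_v^{\rm an}$. Near $\gamma$, write
$$E_v=\bigl(G_v+\delta\log|u|_v\bigr)-\bigl(\lambda_{D,v}+\delta\log|u|_v\bigr).$$
The second bracket is a Weil function for a divisor whose support misses $\gamma$. By Lemma 3.1 it is continuous at $\gamma$.

For $\varepsilon<\rho_v$, let $\Omega_\varepsilon=\{\|y\|_v<\varepsilon\}\subset W_v^{\rm an}$. This is an open neighborhood of $\gamma$. At every $\mathbb C_v$-point $x\ne\gamma$ of $\Omega_\varepsilon$, the first bracket equals $g_v(u(x))$ by Lemma 3.2(3), and $|u(x)|_v<\varepsilon$. Such points are dense in $\Omega_\varepsilon\setminus\{\gamma\}$. So on all of $\Omega_\varepsilon\setminus\{\gamma\}$, the first bracket differs from $g_v(0)$ by at most
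$$\sup_{0<|t|_v<\varepsilon}|g_v(t)-g_v(0)|.$$
This tends to $0$ with $\varepsilon$, by Steps 1 and 2. Thus $E_v$ extends continuously to $\gamma$.

Since $\gamma\in\Sigma$ was arbitrary, $E_v$ is continuous, and hence bounded, on $X_v^{\rm an}$.

### Step 4. Summability

By Step 3 we may discard finitely many places. We now write $g_{\gamma,v}$ and $\psi_{\gamma,v}$ to show the dependence on $\gamma$. For almost all $v$ the following hold.

1. The place $v$ is non-archimedean, and $\rho_v=1$ for every $\gamma\in\Sigma$.
2. We have $\beta_v=\sum_{\gamma\in\Sigma}q_\gamma\lambda_{\gamma,v}$. This follows from Lemma 3.1, because $[B]=\sum_\gamma q_\gamma\gamma$.
3. We have $\min(\lambda_{\gamma,v},\lambda_{\gamma',v})=0$ for distinct $\gamma,\gamma'\in\Sigma$. Indeed, if $y$ and $y'$ are the corresponding generators, this minimum equals $\log\|(1,y,y')\|_v-\log\|(y,y')\|_v$. That is a Weil function for the zero divisor.

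Fix such a place, and let $x\in U(\mathbb C_v)$. If $\lambda_{\gamma,v}(x)=0$ for all $\gamma$, then $\beta_v(x)=0$. By (3.2), $G_v(x)=0$, and so $E_v(x)=0$.

Otherwise $\lambda_{\gamma,v}(x)>0$ for exactly one $\gamma$. By Lemma 3.2, $x=\psi_{\gamma,v}(t)$ with $0<|t|_v<1$, and $\lambda_{\gamma,v}(x)=\ell(t)$. Thus $E_v(x)=g_{\gamma,v}(t)$, and Proposition 2.1(d) gives
$$|E_v(x)|\le(C_\gamma+1)\,|g_{\gamma,v}(0)|.$$
Since $U(\mathbb C_v)$ is dense in $X_v^{\rm an}$, we conclude that, for almost all $v$,
$$\sup_{X_v^{\rm an}}|E_v|\le\sum_{\gamma\in\Sigma}(C_\gamma+1)\,|g_{\gamma,v}(0)| .$$
By (4.3), the right side is summable with the weights $n_v$. This proves Theorem B. ∎

## 5. Consequences

### Proof of Theorem A

The field $k$ is infinite. By Fakhruddin's theorem [Fk, §2], some power $L^{\otimes m}$ embeds $V$ in a projective space $\mathbb P^N_k$ so that $f$ extends to an endomorphism of $\mathbb P^N_k$ of algebraic degree $d$. These data spread out over a nonempty open subset of $X$. Replacing $L$ by $L^{\otimes m}$ multiplies all canonical heights by $m$. So we may assume $V=\mathbb P^N$ and $L=\mathcal O(1)$.

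The geometric Weil height of $f^n(a)$ is $\deg[A_n]$. Hence $\deg D=\hat h_f(a)$.

For $x\in U(\overline K)$, the Weil height of $f_x^n(a_x)$ is $h_{\log\|A_n\|}(x)$. Since $h_\beta(x)$ is finite, (3.2) gives $\hat h_{f_x}(a_x)=h_G(x)$. Therefore
$$\bigl|\hat h_{f_x}(a_x)-h_{\lambda_D}(x)\bigr|\le\sum_vn_v\sup_{X_v^{\rm an}}|E_v|.$$
The right side is independent of $x$, and it is finite by Theorem B.

On $\mathbb P^1$, a real divisor of degree zero is a real combination of principal divisors, so its height is bounded. This gives the second assertion. Over a number field, the height of a degree-zero divisor on any curve is $O(h_X^{1/2})$, by Néron's estimate [BG, §9.3]. This gives the third. ∎

### Proof of Corollary C

Choose $F$ and $A$ with coefficients in $K[t]$, as in [MY, §4]. Let $P_n$ be $A_n$ divided by the monic greatest common divisor of its entries. That divisor is
$$\prod_{\gamma\ne\infty}(t-\gamma)^{\operatorname{ord}_\gamma A_n}.$$
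The homogeneous potential defining $\mu_{f,a,v}$ in [MY] is determined by
$$\mathcal G_v(t,1)=\lim_{n\to\infty}\frac{\log\|P_n(t)\|_v}{\deg P_n}.$$
Put $\eta=\hat h_f(a)=\lim_n d^{-n}\deg P_n>0$. Then
$$\eta\,\mathcal G_v(t,1)=G_v(t)+\sum_{\gamma\ne\infty}\delta_\gamma\log|t-\gamma|_v .$$
The $\delta_\gamma$ are constant on conjugacy classes, and $\deg D=\eta$. So
$$\lambda_{D,v}(t)=\eta\log^+|t|_v-\sum_{\gamma\ne\infty}\delta_\gamma\log|t-\gamma|_v$$
is a Weil function for $D$. With this choice,
$$\mathcal G_v(t_1,t_2)=\log\|(t_1,t_2)\|_v+\eta^{-1}E_v([t_1:t_2]).$$

By Theorem B, $\mathcal G_v$ extends continuously. Thus $\mu_{f,a,v}$ has continuous potentials [MY, Proposition 4.1].

Put $\varepsilon_v=\eta^{-1}\sup|E_v|$. The set $\{\mathcal G_v\le0\}$ lies between the polydiscs of radii $e^{-\varepsilon_v}$ and $e^{\varepsilon_v}$, and $\sum_vn_v\varepsilon_v<\infty$. This is the criterion for quasi-adelicity in [MY, Theorem 2.1]. ∎

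### Proof of Theorem D

(1) The identities of §3.3 hold over the field of meromorphic germs. Define $B$ and $\beta$ as there, and put $q=-\operatorname{ord}_0B$. Choose $\rho\le1$ so small that $t^qB$ is analytic on $|t|<\rho$ and $\beta\le(q+1)\ell$ on the punctured disc. Then (3.2) and (3.3) hold with $\delta=-\lim_n d^{-n}\operatorname{ord}_0A_n$.

As in Step 1 of §4, the function $g$ and the analytic vectors $\Phi_n=t^{-\operatorname{ord}_0A_n}A_n$ satisfy (2.1) with $Q=4q+2$. Proposition 2.1(c) gives the limit. Since $\Phi_n(0)\ne0$, (2.1) also gives
$$\limsup_{t\to0}|g(t)|/\ell(t)\le Qd^{-n}$$
for every $n$. Hence $g=o(\ell)$.

(2) Let $F$ be a homogeneous lift of a complex rational map $f$, and factor $\det DF(z)=\prod_{j=1}^{2d-2}(z\wedge c_j)$ with $c_j\in\mathbb C^2$. DeMarco's formula [D1] states that
$$\operatorname{Lyap}(f)=\sum_{j=1}^{2d-2}\lim_{n\to\infty}d^{-n}\log\|F^n(c_j)\|-\frac2d\log|\operatorname{Res}F|-\log d .$$
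In a meromorphic family, the $c_j$ can be chosen meromorphic after a base change $t=s^m$. The resultant term is a multiple of $\log|s|$ plus a function continuous at $0$. Applying (1) to each $c_j$ proves that $\mathcal E$ has a limit in $[-\infty,\infty)$.

Now suppose the family is algebraic and defined over $\overline{\mathbb Q}$. On a finite cover of the base, defined over a number field, the $c_j$ can be chosen to be vectors of rational functions. Theorem B, at the given archimedean place, shows that each of the $2d-2$ normalized escape rates has a finite limit. Hence so does $\mathcal E$. ∎
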